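# Exponential, polynomial and intermediate Dehn functions of metabelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented metabelian group has at most exponential Dehn function, answering a question of W. Wang, and we determine exactly when the Dehn function is exponential. We give a general criterion for a polynomial bound. It implies that every finitely generated metabelian group embeds in a finitely presented metabelian group with polynomially bounded Dehn function. Finally, we construct a finitely presented metabelian subgroup of $\mathrm{GL}_3(\mathbb C)$ whose Dehn function is superpolynomial and subexponential. The method extends Aschenbrenner's local–global approach to ideal membership over $\mathbb Z$ to the archimedean place.

## 1. Introduction

The Dehn function $\delta_G(n)$ of a finitely presented group is the largest area of a null word of length at most $n$. Up to the usual equivalence $\simeq$, it is independent of the presentation and unchanged on passing to a subgroup of finite index. The *relative* Dehn function of a finitely generated metabelian group is its analogue in the variety of metabelian groups.

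### Previous results

Wang [W1] bounded both functions by $2^{n^{2k}}$ for metabelian groups whose abelianization has rank $k\ge1$. For $k=1$ he obtained an exponential bound, and a polynomial bound in the relative case [W2]. He asked whether the two functions are always at most exponential ([W1, Question 1.1], [W3, Problem 1.1]).

Cornulier and Tessera [CT2] proved that the Dehn function of a connected Lie group or a polycyclic group is either polynomially bounded or exponential. In [CT1] they proved quadratic bounds for certain metabelian lattices over local fields. Kassabov and Riley [KR] showed that Baumslag's group has exponential Dehn function.

Every finitely generated metabelian group embeds in a finitely presented one, by Baumslag [Ba] and Remeslennikov. Metabelian overgroups with polynomial Dehn function were known in special cases, such as solvable Baumslag–Solitar groups and lamplighter groups [AO, CT1, KR]. For free metabelian groups and $\mathbb Z^m\wr\mathbb Z^k$, Wang [W1] obtained overgroups with exponential Dehn function.

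### New results

**Theorem A.** *Every finitely presented metabelian group has at most exponential Dehn function. Every finitely generated metabelian group has polynomially bounded relative Dehn function.*

After passing to finite index, and setting aside virtually abelian groups, we may assume that the finitely generated group $G$ is an extension
$$1\to A\to G\xrightarrow{\ \pi\ }Q=\mathbb Z^k\to1,\qquad k\ge1, \tag{1}$$
with $A$ abelian. The extension need not split. Conjugation makes $A$ a finitely generated module over $\Lambda=\mathbb Z[X_1^{\pm1},\dots,X_k^{\pm1}]$. Let $I$ be its annihilator and $V\subset(\mathbb C^*)^k$ the zero set of $I$.

A *point* of $A$ is a ring homomorphism $x:\Lambda\to K$ with $x(I)=0$. Here $K$ is either $\mathbb C$ with its usual absolute value, or a field with a possibly trivial ultrametric absolute value. Write $|f|_x=|x(f)|$. The *weight* of $x$ is
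$$(\log|X_1|_x,\dots,\log|X_k|_x)\in\mathbb R^k .$$
Two points are *opposite* if their weights are nonzero and are negative multiples of each other.

**Theorem B.** *Let $G$ be as in (1). If $G$ is finitely presented and $A$ has two opposite points, then $\delta_G(n)\simeq e^n$. If $A$ has no opposite points, then $G$ is finitely presented and $\delta_G(n)\le e^{o(n)}$.*

**Theorem C.** *Suppose that $A$ has no opposite points and that every point of $V$ on the unit torus is isolated in $V$. Then $\delta_G$ is polynomially bounded.*

**Theorem D.** *Every finitely generated metabelian group embeds in a finitely presented metabelian group with polynomially bounded Dehn function.*

The condition on the unit torus cannot be dropped, so the polynomial–exponential dichotomy fails for metabelian groups.

**Theorem E.** *There is a finitely presented metabelian group $G\le\mathrm{GL}_3(\mathbb C)$ and a constant $c>0$ such that $e^{c\sqrt n}\le\delta_G(n)\le e^{o(n)}$ as $n\to\infty$.*

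We do not determine the exact Dehn function of this group.

### Method and tools

Aschenbrenner [As] solves linear equations over $\mathbb Z[X]$ by solving them over $\mathbb Q[X]$ and over the completions $\mathbb Z_p\langle X\rangle$, where he proves an effective form of flatness. He then patches the solutions. Areas depend on the sizes of coefficients, so we also complete at the archimedean place. There Hörmander's division theorem supplies effective flatness, and rounding along integral syzygies does the patching.

Weights are taken from Bieri–Groves [BG] and from the adelic amoebas of [EKL]. Opposite points are an analogue of the SOL obstruction of [CT2]. Section 4 quantifies the argument of Bieri and Strebel [BS]. The induction on scales in Section 8 follows an idea of Gromov [Gr].

We identify vectors $\chi\in\mathbb R^k$ with linear forms, and $|\cdot|$ is the Euclidean norm. We use the following published results.

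**(BS)** [BS, Theorem 5.1]. The group $G$ in (1) is finitely presented if and only if, for every unit vector $\chi$, there is $\lambda\equiv1\pmod I$ such that $\chi>0$ on $\operatorname{supp}\lambda$ or $\chi<0$ on $\operatorname{supp}\lambda$.

**(H)** [H, Theorem 7.6.11]. Let $P$ be a polynomial matrix on $\mathbb C^d$ and $\varphi$ a Lipschitz plurisubharmonic function. There are constants $C,M$ such that for every entire vector $u$ there is an entire vector $v$ with $Pv=Pu$ and
$$\int|v|^2e^{-\varphi}(1+|z|^2)^{-M}\le C\int|Pu|^2e^{-\varphi}.$$

**(Be)** [Be, Theorem 1.2.1]. Every nonzero commutative Banach ring has a bounded multiplicative seminorm with $|1|=1$. Hence, if $J$ is an ideal of a normed ring and $1$ is not in the closure of $J$, some such seminorm vanishes on $J$ and is at most the given norm.

If $\chi>0$ on $\operatorname{supp}\lambda$, then $|\lambda|_x<1$ at every ultrametric point of weight $-s\chi$ with $s>0$. So (BS) forbids two opposite ultrametric points. In particular, Theorem C applies to *every finitely presented metabelian group with torsion commutator subgroup*, since then $V=\emptyset$.

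## 2. Membership with polynomial norms

Put $\Lambda_{\mathbb R}=\Lambda\otimes\mathbb R$. For a vector $f$ over $\Lambda_{\mathbb R}$, let $\|f\|$ be the sum of the absolute values of its coefficients, and let $\operatorname{rad}f=\max\{|q|:q\in\operatorname{supp}f\}$. We write $\lfloor f\rfloor$ and $\{f\}$ for the coefficientwise integral and fractional parts. If $\operatorname{rad}f=O(n)$, then $\|\{f\}\|=O(n^k)$.

Fix a matrix $P$ over $\Lambda$ with $l$ columns. In this section $n\ge1$, and constants depend only on $P$.

**Lemma 2.1.** *Let $R$ be $\Lambda$ or $\Lambda_{\mathbb R}$. If $f\in PR^l$ and $\operatorname{rad}f\le n$, then $f=Pg$ with $g\in R^l$ and $\operatorname{rad}g=O(n)$.*

*Proof.* Filter $R$ by the $\ell^1$-length of exponents. The Rees ring is generated over $\mathbb Z$ or $\mathbb R$ by $T$ and the $X_i^{\pm1}T$, so it is Noetherian. The Rees module of $PR^l$, for the induced filtration, therefore has finitely many homogeneous generators. Hence $f$ is a combination of finitely many fixed elements of $PR^l$ with coefficients of radius $O(n)$. ∎

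**Lemma 2.2 (the archimedean place).** *If $f\in P\Lambda_{\mathbb R}^l$ and $\operatorname{rad}f\le n$, then $f=Pg$ with $g\in\Lambda_{\mathbb R}^l$, $\operatorname{rad}g=O(n)$ and $\|g\|\le Cn^C\|f\|$.*

*Proof.* Multiplying by a monomial, assume that the entries of $P$ are polynomials of degree at most $d$. Homogenize them to degree $d$, obtaining a matrix $\tilde P$ on $\mathbb C^{k+1}$. Let $\varphi(z)=\max|z_i|$, and take an integer $M$ as in (H).

By Lemma 2.1, after multiplying $f$ by a monomial we have $f=Pg_0$ with $g_0$ polynomial of degree at most $j$, where $M\le j=O(n)$. Let $u$ be the homogenization of $g_0$ to degree $j$. Then $\tilde Pu$ has the same coefficients as $f$.

Take $v$ from (H). Both measures in (H) are invariant under the unit torus, so monomials are orthogonal for both. We may therefore replace $v$ by its homogeneous part of degree $j$.

For a monomial $z^\alpha$ of degree $i$, integration over polydiscs gives
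$$\int|z^\alpha|^2\psi(\varphi(z))=c_\alpha(2i+2k+2)\int_0^\infty\rho^{2i+2k+1}\psi(\rho)\,d\rho,\qquad c_\alpha=\prod_s\frac{\pi}{\alpha_s+1}.$$
Here $(i+1)^{-k-1}\le c_\alpha\le\pi^{k+1}$. Restrict the left side of (H) to $\varphi\ge1$, where $1+|z|^2\le(k+2)\varphi^2$, and use $\int_1^\infty\rho^ae^{-\rho}d\rho\ge a!/e$. For the $\ell^2$-norms of the coefficients we obtain
$$\|v\|_2^2\le Cn^C\,\frac{(2j+2d+2k+1)!}{(2j+2k+1-2M)!}\,\|f\|_2^2\le C'n^{C'}\|f\|^2 .$$
Dehomogenize $v$, take real parts, and undo the monomial multiplication. The result has $O(n^k)$ coefficients, so its $\ell^1$-norm satisfies the stated bound. ∎

**Lemma 2.3 (patching).** *Suppose that $f\in P\Lambda^l$ and that $f=Pg$ with $g$ real and $\operatorname{rad}g\le n$. Then $f=Pg'$ with $g'\in\Lambda^l$, $\operatorname{rad}g'=O(n)$ and $\|g'-g\|=O(n^k)$.*

*Proof.* Lemma 2.1 gives an integral solution $g_0$ of radius $O(n)$. Let the columns of $P_1$ generate $\ker P$ over $\Lambda$. Since $\mathbb R$ is flat over $\mathbb Z$, they also generate the kernel over $\Lambda_{\mathbb R}$. By Lemma 2.1, $g_0-g=P_1h$ with $\operatorname{rad}h=O(n)$. Take
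$$g'=g_0-P_1\lfloor h\rfloor=g+P_1\{h\}.\qquad∎$$

A nonzero integral vector has norm at least $1$, so the last two lemmas give the following.

**Theorem 2.4.** *If $f\in P\Lambda^l$ and $\operatorname{rad}f\le n$, then $f=Pg$ with $g\in\Lambda^l$, $\operatorname{rad}g\le Cn$ and $\|g\|\le Cn^C\|f\|$.*

The corresponding bound in [W1] is $C^{n^{2k}}\|f\|$.

## 3. Moving the element 1 into a half-space

Call a unit vector $\chi$ *free* if no point has weight $-s\chi$ with $s>0$. If there are no opposite points, then for every $\chi$ at least one of $\pm\chi$ is free.

**Lemma 3.1.** *Let $\chi$ be free.*

*(a) There is $\lambda\in\Lambda$ with $\lambda\equiv1\pmod I$ and $\chi>0$ on $\operatorname{supp}\lambda$.*

*(b) For every $\varepsilon>0$ there is $\nu=\sum\nu_qX^q\in\Lambda$ with $\nu\equiv1\pmod I$ and $\sum|\nu_q|e^{-\varepsilon\chi(q)}<1/4$.*

*(c) Let $I'\supset I$ be an ideal of $\Lambda_{\mathbb R}$ with no zero on the unit torus. There is $\mu\equiv1\pmod{I'}$ with $\chi>0$ on $\operatorname{supp}\mu$ and $\|\mu\|\le1/2$.*

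*Proof.* By Ostrowski's theorem, a multiplicative seminorm on $\Lambda$ vanishing on $I$ is a positive power of $|\cdot|_x$ for some point $x$.

(a) Give $\Lambda$ the norm $f\mapsto\max_{q\in\operatorname{supp}f}e^{-\chi(q)}$. A multiplicative seminorm below this norm satisfies $|X^q|\le e^{-\chi(q)}$ for all $q$. Applying this to $\pm q$ gives equality. Since $\chi$ is free, no such seminorm vanishes on $I$. By (Be), some $\lambda\equiv1$ has norm less than $1$.

(b) Let $\Lambda^+$ be the subring spanned by the $X^q$ with $\chi(q)\ge0$, with the norm $\sum|f_q|e^{-\varepsilon\chi(q)}$. By (Be), it suffices to exclude a multiplicative seminorm below this norm that vanishes on $I\cap\Lambda^+$.

Suppose such a seminorm kills a monomial $X^q$. Then $\chi(q)>0$, because the other monomials are units. Every $X^p$ with $\chi(p)>0$ has a power divisible by $X^q$ in $\Lambda^+$, so it is killed too. Then $|\lambda|=0=|1-\lambda|$, which is impossible.

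The seminorm therefore extends to $\Lambda$, and it vanishes on $I$. The linear form $u(q)=\log|X^q|$ satisfies $u+\varepsilon\chi\le0$ on the lattice points of the half-space $\chi\ge0$, hence on the whole half-space. Thus $u=-s\chi$ with $s\ge\varepsilon$, contradicting freeness.

(c) Repeat (b) over $\mathbb R$, with $I'$ and $\varepsilon=0$. The seminorm is the usual absolute value on $\mathbb R$, so it comes from a complex zero of $I'$, of weight $-s\chi$ with $s\ge0$. Both $s>0$ and $s=0$ are excluded. Hence there are elements congruent to $1$, supported in $\chi\ge0$, of arbitrarily small norm. Multiply one of them by $\lambda$. ∎

## 4. Areas of commutators

This section is purely combinatorial. Let $T=\{t_1,\dots,t_k\}$ and let $\mathcal A$ be another alphabet, possibly infinite. Let $\pi$ send $t_i$ to the $i$th basis vector of $Q$, and $\mathcal A$ to $0$. Write
$$t^q=t_1^{q_1}\cdots t_k^{q_k},\qquad {}^wb=wbw^{-1},\qquad {}^qb={}^{t^q}b,\qquad [a,b]=aba^{-1}b^{-1}.$$
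Consider a set of relators containing, for all $s,s'\in T^{\pm1}$ with different indices, a relation
$$ss'=s's\,c,\qquad c\in\mathcal A. \tag{R}$$
The *cost* of converting one word into another is the number of relators used. Put
$$D(n)=1+\sup\{\operatorname{Area}[a,{}^qb]: a,b\in\mathcal A^{\pm1},\ |q|\le n\}.$$

**Lemma 4.1.** *(a) Let $w$ be a $T$-word of length $\ell$ whose suffixes all satisfy $|\pi|\le n$. Converting ${}^wb$ into ${}^{\pi(w)}b$ costs at most $2k\ell nD(n)$. Hence $\operatorname{Area}[a,{}^wb]\le(4k\ell n+1)D(n)$.*

*(b) Let $w$ be obtained from $t^q$ by inserting at most $h$ letters of $T^{\pm1}$, where $h\ge1$ and $n=|q|\ge25h$. Then*
$$\operatorname{Area}[a,{}^wb]\le D(|\pi(w)|)+O_{k,h}(n^3)\,D(3n/4).$$

*Proof.* (a) By induction on suffixes, it suffices to treat $w=st^q$ with $|q|\le n$ at cost $2knD(n)$. Move $s$ to the right, past the at most $kn$ letters of smaller index. Each move uses (R) twice and creates a subword $c\,({}^{q'}b)\,c^{-1}$, where $t^{q'}$ is a suffix of $t^q$. Removing $c^{\pm1}$ costs at most $D(n)-1$.

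(b) Sort $w$ by index using $O_{k,h}(n)$ adjacent transpositions, each involving an inserted letter. The sorted word freely reduces to $t^{\pi(w)}$.

Consider one transposition. Let $w_1w_2$ be the resulting word, where $w_1$ ends with the transposed pair. Four uses of (R) convert the old commutator into $[a,\gamma y\gamma^{-1}]$, where $\gamma={}^{w_1}c$ and $y={}^{w_1w_2}b$. We can remove $\gamma$ by commuting it either with $a$ or with $y$. Therefore
$$\operatorname{Area}[a,\gamma y\gamma^{-1}]\le\operatorname{Area}[a,y]+2\min\bigl(\operatorname{Area}[a,{}^{w_1}c],\ \operatorname{Area}[c,{}^{w_2}b]\bigr).$$

Without the inserted letters, $w_1$ and $w_2$ are a prefix $t^p$ and the complementary suffix $t^{q-p}$ of $t^q$. Since $\langle p,q-p\rangle\ge0$, one of $|p|$ and $|q-p|$ is at most $n/\sqrt2$. So all suffixes of one of $w_1,w_2$ satisfy $|\pi|\le n/\sqrt2+h\le3n/4$. By (a), the minimum is $O_{k,h}(n^2)D(3n/4)$. ∎

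**Proposition 4.2.** *Let $\varepsilon>0$ and let $\mathcal L$ be a finite set of finite lists $(p_i)$ in $Q$. Assume that:*

1. *for every unit vector $\chi$, some list satisfies $\sum e^{\varepsilon\chi(p_i)}<1/4$ or $\sum e^{-\varepsilon\chi(p_i)}<1/4$;*
2. *for every list and every $b\in\mathcal A^{\pm1}$ there is a "pushing relator" $b=\prod_i{}^{p_i}b_i$ with $b_i\in\mathcal A^{\pm1}$.*

*Then $D(n)\le D(\rho)e^{\varepsilon n}$ for all $n$, where $\rho$ depends only on $k,\varepsilon,\mathcal L$.*

*Proof.* Let $h\ge1$ bound the lengths of all the words $t^{p_i}$. Take $\rho$ large and put $E=D(\rho)$. We prove $1+\operatorname{Area}[a,{}^qb]\le Ee^{\varepsilon|q|}$ by induction on the integer $|q|^2$. We may assume $n=|q|>\rho$. Put $\chi=q/n$.

In the first case of (1), apply the pushing relator to $b$ and put $w_i=t^qt^{p_i}$. In the second case, apply it to $a$ and put $w_i=(t^{p_i})^{-1}t^q$. At cost $2$, the commutator becomes a product of conjugates of commutators $[a_i,{}^{w_i}b_i]$ with $a_i,b_i\in\mathcal A^{\pm1}$.

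In both cases $\sum e^{-\varepsilon|\chi(p_i)|}<1/4$, and for large $\rho$,
$$|\pi(w_i)|\le n-|\chi(p_i)|+\frac{h^2}{2n}<n .$$
Lemma 4.1(b) and the induction hypothesis give
$$1+\operatorname{Area}[a,{}^qb]\le3+\tfrac14Ee^{\varepsilon n+\varepsilon h^2/2n}+O_{k,\mathcal L}(n^3)\,Ee^{3\varepsilon n/4}.$$
This is at most $Ee^{\varepsilon n}$ once $\rho$ is large in terms of $k,\varepsilon,\mathcal L$. ∎

**Remark 4.3.** This recursion has depth at most $n^2$. New letters of $\mathcal A$ enter only through (R), or through a pushing relator applied to a letter already present.

**Lemma 4.4.** *Let $w$ be a word over $T\cup\mathcal A$ of length $\ell$ whose prefixes satisfy $|\pi|\le n$, where $n\ge1$. Using (R) at most $k\ell n$ times, one can convert $w$ into $\bigl(\prod_j{}^{w_j}a_j\bigr)t^{\pi(w)}$ with at most $k\ell n$ factors. Each $w_j$ is a $T$-word of length at most $kn+1$ with $|\pi(w_j)|\le n+1$. Each $a_j\in\mathcal A^{\pm1}$ occurs in $w$ or in (R).*

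*Proof.* Read $w$ from the left. For $a\in\mathcal A^{\pm1}$, use $t^qa=({}^qa)t^q$. For $s\in T^{\pm1}$, move $s$ leftwards into its place in $t^qs$. This takes at most $kn$ uses of (R), and each resulting $c$ is moved to the left as a conjugate. ∎

## 5. The upper bounds in Theorems A and B

Choose $t_1,\dots,t_k\in G$ lifting the basis of $Q$. Choose a finite set $\mathcal A\subset A$, of size $m$, that generates the module $A$ and contains the elements $c$ required in (R). Write $f\mapsto\bar f$ for the surjection $\Lambda^m\to A$, and let $N=P\Lambda^l$ be its kernel.

A *word of type $f$* is a product of factors ${}^qa^{\pm1}$ whose corresponding vectors $\pm X^qe_a\in\Lambda^m$ add up to $f$. If $G$ is finitely presented, fix a finite presentation on $T\cup\mathcal A$ containing (R) and, for each column of $P$, a word of that type.

**Proposition 5.1.** *A null word of length $\ell$ whose prefixes satisfy $|\pi|\le n$, where $n\ge1$, has area at most $C(\ell n)^CD(Cn)$.*

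*Proof.* By Lemmas 4.4 and 4.1(a), convert the word into a word of some type $f\in N$, with at most $k\ell n$ factors, all with $|q|\le n+1$. Write $f=Pg$ as in Theorem 2.4.

Append the $\|g\|$ conjugates of column relators and their inverses prescribed by $-g$, and apply Lemma 4.1(a) again. The result has type $0$ and polynomially many factors, all with $|q|=O(n)$.

Interchanging ${}^qa$ and ${}^{q'}b$ costs $\operatorname{Area}[a,{}^wb]$ with $w=(t^q)^{-1}t^{q'}$, which is $O(n^2)D(Cn)$. After polynomially many interchanges, all factors cancel. ∎

**Proof of Theorem A.** An element $\nu\equiv1\pmod I$ gives a list in which each $p$ is repeated $|\nu_p|$ times. It also gives pushing relators valid in $G$, because $\nu$ acts on $A$ as the identity.

By (BS) and compactness of the sphere, there are finitely many such lists such that every unit vector is strictly positive or strictly negative on one of them. By compactness again, condition (1) of Proposition 4.2 holds for large $\varepsilon$. Adding finitely many relators changes areas by at most a constant factor. So $D(n)\le Ce^{\varepsilon n}$, and Proposition 5.1 gives an exponential bound for $\delta_G$.

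Now let $G$ be only finitely generated. Let $\hat\delta(n)$ be the maximum of $\min\{\|g\|:g\in\Lambda^l,\ Pg=f\}$ over all $f\in N$ with $\|f\|,\operatorname{rad}f\le n$. This dominates Wang's Dehn function of the module $A$. By [W1] (restated in [W2]), the relative Dehn function is invariant under finite index and is $\preceq\max\{\hat\delta(n^3)^3,n^6\}$. Theorem 2.4 bounds $\hat\delta$ by a polynomial. ∎

**Proof of the second assertion of Theorem B.** Lemma 3.1(a) and (BS) show that $G$ is finitely presented.

Fix any $\varepsilon>0$. The inequality in Lemma 3.1(b) is an open condition on $\chi$, so finitely many elements $\nu$ give lists satisfying Proposition 4.2. Hence $D(n)\le C_\varepsilon e^{\varepsilon n}$ for our fixed presentation. Proposition 5.1 gives $\limsup n^{-1}\log\delta_G(n)\le C\varepsilon$, with $C$ independent of $\varepsilon$. ∎

## 6. A lower bound

We need a bound that also applies to nearly opposite points. For $g\in G$, abbreviate $x(X^{\pi(g)})$ to $x(g)$ and $u(\pi(g))$ to $u(g)$. An *$x$-cocycle* is a map $\beta:G\to K$ with $\beta(gh)=\beta(g)+x(g)\beta(h)$.

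**Lemma 6.1.** *Fix $B\ge1$ and a finite presentation of $G$ whose generators include $t\in G$ and $a,b\in A$. There is a constant $C$ with the following property.*

*Let $x_1,x_2$ be points with weights $u_1,u_2$, and suppose $|u_2+\sigma u_1|\le\eta$ for some $\sigma>0$. Let $\beta_j$ be $x_j$-cocycles with $|\beta_j|\le B$ on the generators, $\beta_j(t)=0$ and $\beta_1(a)=\beta_2(b)=1$. For $n\ge1$, put $L_1=e^{nu_1(t)}$ and $L_2=e^{-nu_2(t)}$. Then*
$$\delta_G(8n+4)+n\ \ge\ C^{-1}\min\bigl\{\eta^{-1},\ L_1e^{-C|u_1|},\ L_2e^{-C|u_2|}\bigr\}.$$

*Proof.* We may assume that $L_1,L_2\ge C$, with $C$ large. Define $\Phi:G\to[0,1]^2$ by $\Phi_j(g)=\min(1,|\beta_j(g)|/L_j)$. On an oriented edge $(g,g')$ of the Cayley graph, put
$$\omega(g,g')=\tfrac12\bigl(\Phi_2(g)+\Phi_2(g')\bigr)\bigl(\Phi_1(g')-\Phi_1(g)\bigr).$$
This is antisymmetric in $g,g'$. By summation by parts, exchanging $\Phi_1$ and $\Phi_2$ changes only the sign of the sum of $\omega$ around a loop.

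Let $a_1=t^nat^{-n}$ and $b_1=t^{-n}bt^n$, and consider the loop $w=[a_1,b_1]$. The map $\Phi$ is constant along $t$-edges. We have
$$|\beta_1(a_1)|=L_1,\quad|\beta_1(b_1)|\le B/L_1,\quad|\beta_2(b_1)|=L_2,\quad|\beta_2(a_1)|\le B/L_2 .$$
So the values of $\Phi$ at $1,a_1,a_1b_1,b_1$ are close to the four corners of the square, in cyclic order. Hence $|\omega(w)|\ge1/2$.

Take a van Kampen diagram for $w$ with $S$ cells. Its vertices satisfy $|\pi(g)|\le C_1(S+n)$. If $C_1(S+n)\eta>1$, we are done. Otherwise every vertex satisfies $u_2(g)+\sigma u_1(g)\le1$, so $u_1(g)\le0$ or $u_2(g)\le1$.

For a generator $s$ we have $|\beta_j(gs)-\beta_j(g)|\le Be^{u_j(g)}$. Consequently, for each cell there is $j$ such that $\Phi_j$ changes by at most $C_2e^{C_2|u_j|}/L_j$ along each of its edges. The sum of $\omega$ around that cell is bounded by a constant times this quantity. Summing over the $S$ cells proves the lemma. ∎

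**Proof of the first assertion of Theorem B.** Let $x_1,x_2$ be opposite points, with values in $K_1,K_2$. Choose $t\in G$ with $u_1(t)>0>u_2(t)$.

The prime $\ker x_j$ lies in the support of the finitely generated module $A$, so $A\otimes_\Lambda K_j\ne0$. Hence there are $\Lambda$-linear maps $\phi_j:A\to K_j$ and elements $a,b\in A$ with $\phi_1(a)=\phi_2(b)=1$. Put
$$\beta_j(g)=\frac{\phi_j([t,g])}{x_j(t)-1}.$$
The identity $[t,gh]=[t,g]\cdot g[t,h]g^{-1}$ shows that $\beta_j$ is an $x_j$-cocycle. It extends $\phi_j$ and vanishes at $t$. Lemma 6.1 with $\eta=0$ gives an exponential lower bound, and Theorem A gives the upper bound. ∎

## 7. Proof of Theorem E

The construction combines two varieties. One passes through the unit torus. The other has a branch going to infinity whose weights are exponentially close to being opposite to weights of the first.

### The group

Let $\mathcal F$ consist of the ten polynomials $1\pm h$ with $h\in\{z,\ iz,\ z^2,\ iz^2,\ z+z^2\}$. Put
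$$R_1=\mathbb Z[i][z,\ f^{-1}:f\in\mathcal F].$$
Define units of $R_1$ by
$$g_0=\frac1{i+z^2},\qquad g_1=\frac{1+z}{1-z},\qquad g_2=\frac{1-iz}{1+iz},\qquad g_3=\frac1{1-z},$$
and let $g_4,\dots,g_{13}$ be the products $(1+z)^2f$ with $f\in\mathcal F$. Since $g_1/g_3=1+z$ and $i+z^2=i(1-iz^2)$, the $g_j$ generate the same group as $\mathcal F\cup\{i\}$.

Let $\mathcal E$ consist of the sixteen polynomials $1+s_1,\dots,1+s_{13}$, $1-s_1$ and $1\pm2s_1$. Put
$$R_2=\mathbb Z[\tfrac12][s_1^{\pm1},\dots,s_{13}^{\pm1},\ f^{-1}:f\in\mathcal E].$$
Let the thirty generators of $Q=\mathbb Z^{30}$ act on $A=R_1\oplus R_2$ by multiplication by
$$(g_0,2),\qquad(g_j,s_j)\ \ (1\le j\le13),\qquad(1,f)\ \ (f\in\mathcal E).$$

Both maps $\Lambda\to R_j$ are onto. So $G=A\rtimes Q$ is generated by $Q$, $a=(1,0)$ and $b=(0,1)$, and every point factors through $R_1$ or $R_2$. The action of $Q$ on $R_2$ is faithful. Embedding both rings in $\mathbb C$ therefore realizes $G$ as a group of matrices
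$$\begin{pmatrix}*&0&*\\0&*&*\\0&0&1\end{pmatrix}.$$

### There are no opposite points

We use two facts about a complex number $h$:

* **(i)** If $|1+h|\le1$ and $|1-h|\le1$, then $h=0$.
* **(ii)** The sign of $\log|(1+h)/(1-h)|$ is the sign of $\operatorname{Re}h$.

A point of $R_1$ has weight zero if $|f|=1$ for all $f\in\mathcal F$. This holds in particular if $z=0$ at that point. Suppose that $x,y$ are opposite.

**Case 1: both points are on $R_1$.**

Suppose first that both are complex, with values $\zeta,\zeta'$ of $z$. By (ii), each of $\operatorname{Re}z$, $\operatorname{Im}z$, $\operatorname{Re}z^2$, $\operatorname{Im}z^2$ has opposite signs at $\zeta$ and $\zeta'$, or vanishes at both. But $\operatorname{Im}z^2=2\operatorname{Re}z\operatorname{Im}z$ then has the same sign at both, so it vanishes. Thus $\zeta,\zeta'$ lie on the same coordinate axis. Now $\operatorname{Re}z^2$ has the same sign at both, so it vanishes too. Hence $\zeta=0$, a contradiction.

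Suppose next that one point, say $y$, is ultrametric with $|z|_y>1$. Then $|f|_y>1$, and so $|f|_x<1$, for all $f\in\mathcal F$. By (i), $x$ is ultrametric. But then $|1+z|_x<1$ implies $|z+z^2|_x<1$, so $|1+z+z^2|_x=1$, a contradiction.

In the remaining case one point, say $y$, is ultrametric with $|z|_y\le1$. Then $|f|_y\le1$ for all $f\in\mathcal F$. The point $x$ cannot be of the same kind, so it is complex. We choose $h$ with $|1\pm h|_y=1$ as follows.

* If $|1+z|_y<1$, take $h=z+z^2$.
* If $|1\pm z|_y=1$, take $h=z$.
* If $|1+z|_y=1>|1-z|_y$, take $h=iz$. Indeed $|2|_y=1$, so $(1+iz)(1-iz)=2-(1-z)(1+z)$ has absolute value $1$.

Then $|1\pm h|_x=1$, so $x(h)=0$ by (i). Since $1+z$ is a unit, $x(z)=0$, a contradiction.

**Case 2: both points are on $R_2$.**

If one of them, say $x$, is complex, then $|2|_y<1$ and $y$ is ultrametric. One of $h=s_1,2s_1$ has $|h|_y\ne1$, and for that choice $|1\pm h|_y\ge1$. Hence $|1\pm h|_x\le1$, so $x(h)=0$. This is impossible because $h$ is a unit.

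Suppose both are ultrametric. If $|s_j|_x>1$, then both $|s_j|_y$ and $|1+s_j|_y$ are less than $1$, which is impossible. By symmetry, all $|s_j|\le1$ at both points. Both weights then have nonpositive coordinates, so they are not opposite.

**Case 3: $x$ is on $R_1$ and $y$ is on $R_2$.**

Here $|f|_y=1$ for all $f\in\mathcal E$. By (i), $y$ is ultrametric, and then $|s_j|_y\le1$ and $|2|_y\le1$. Hence $|g_j|_x\ge1$ for $0\le j\le13$.

If $x$ is complex, with $x(z)=\zeta$, the conditions on $g_1,g_2$ give $\operatorname{Re}\zeta,\operatorname{Im}\zeta\ge0$. Since $|g_0|_x^{-2}=1+2\operatorname{Im}\zeta^2+|\zeta|^4$, the condition on $g_0$ forces $\zeta=0$.

If $x$ is ultrametric, the condition on $g_3$ gives $|z|_x\le1$. The conditions on $g_4,\dots,g_{13}$ then force $|f|_x=1$ for all $f\in\mathcal F$.

In either case $x$ has weight zero, a contradiction.

By Theorem B, $G$ is finitely presented and $\delta_G(n)\le e^{o(n)}$.

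### Nearly opposite points

For small $\varepsilon>0$, let $x_1$ be the complex point $z=\varepsilon(1+i)$ of $R_1$. Then $|g_0|_{x_1}=(1+2\varepsilon^2)^{-1}$. The expansion $\log|1+h|=\operatorname{Re}h+O(|h|^2)$ gives
$$\varepsilon/2\le\log|g_j|_{x_1}\le4\varepsilon\qquad(1\le j\le13).$$
Put $\sigma=\log2/\log(1+2\varepsilon^2)$, which has order $\varepsilon^{-2}$. Let $x_2$ be the complex point of $R_2$ given by $s_j=|g_j|_{x_1}^{-\sigma}$. Then $0<s_j\le e^{-c/\varepsilon}$ for a constant $c>0$.

The first fourteen coordinates of $u_2+\sigma u_1$ vanish. The others are $\log|f|_{x_2}=O(e^{-c/\varepsilon})$ for $f\in\mathcal E$.

Apply Lemma 6.1 with $t=(g_3,s_3)$, $B=1$ and $\beta_j(r_1,r_2;q)=x_j(r_j)$. Both $u_1(t)$ and $|u_1|$ have order $\varepsilon$, and both $-u_2(t)$ and $|u_2|$ have order $1/\varepsilon$. For large $n$, uniformly in small $\varepsilon$, we get
$$\delta_G(8n+4)+n\ge c'\min\{e^{c/\varepsilon},\ e^{c'n\varepsilon}\}.$$
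Taking $\varepsilon=n^{-1/2}$ proves Theorem E. ∎

## 8. Proof of Theorem C

By Theorem B, $G$ is finitely presented. We keep the notation of Section 5. The plan is to apply Section 4 at every scale $r$, with constants independent of $r$.

By the hypothesis on $V$ and primary decomposition, $I\Lambda_{\mathbb R}=I'I''$ with $I',I''$ comaximal. Here $I'$ has no zero on the unit torus, while $\Lambda_{\mathbb R}/I''$ has finite dimension $d$ and all zeros of $I''$ lie on the unit torus.

For $q\in Q$ put $\Delta_q=\prod_\alpha(1-X^q/\alpha)$, where $\alpha$ runs over the $d$ eigenvalues of $X^q$ on $\Lambda_{\mathbb R}/I''$. By Cayley–Hamilton, $\Delta_q\in I''$. As a polynomial in $X^q$, it has constant term $1$, leading coefficient $\pm1$ and norm at most $2^d$.

For an integer $r\ge1$, to *cut* $f$ means to write $f=\sum_zX^{rz}f_z$ with each $f_z$ supported in $\square=\{0,\dots,r-1\}^k$. No constant below depends on $r$.

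**Lemma 8.1.** *Fix a free $\chi$ and $\kappa\ge1$. For $f\in\Lambda^m$ with $\operatorname{rad}f\le\kappa r$ there is $f'\in f+N$ such that*
$$\operatorname{rad}f'=O(r),\qquad\chi\ge(1+\sqrt k)r\ \text{ on }\operatorname{supp}f',\qquad\|f'\|=O(\|f\|+r^k).$$

*Proof.* Take $\lambda,\mu$ from Lemma 3.1, and $q$ with $\chi(q)>0$. For an integer $i\ge1$, define $\theta$ by
$$1-\theta=(1-\mu^i)\Delta_{iq}\in I\Lambda_{\mathbb R}.$$
Then $\|\theta\|=O(1)$, $\operatorname{rad}\theta=O(i)$, and $\chi\ge ci$ on $\operatorname{supp}\theta$ for a constant $c>0$.

Fix generators $\phi_1=1-\lambda,\phi_2,\dots$ of $I$. By Lemma 2.1, $1-\theta=\sum b_s\phi_s$ with $\operatorname{rad}b_s=O(i)$. Thus
$$\theta-\lambda^j=\theta(1+\lambda+\dots+\lambda^{j-1})\phi_1-\lambda^j\sum b_s\phi_s=\sum h_s\phi_s .$$
If $j$ is a large fixed multiple of $i$, then $\operatorname{rad}h_s=O(i)$ and $\chi\ge ci$ on $\operatorname{supp}h_s$. Take $i$ to be a large fixed multiple of $r$, and put
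$$f'=\lambda^jf+\sum\phi_s\lfloor h_sf\rfloor=\theta f-\sum\phi_s\{h_sf\}.$$
The first expression shows that $f'\in f+N$. The second gives the three bounds. ∎

**Lemma 8.2.** *There is a constant $K$ such that, for every $M$, each $f\in N$ with $\operatorname{rad}f\le Mr$ is a sum of $O_M(1)$ terms $X^{rz_j}f_j$ with*
$$f_j\in N,\qquad\operatorname{rad}f_j\le Kr,\qquad|z_j|=O_M(1),\qquad\|f_j\|=O_M(\|f\|+r^k).$$

*Proof.* We first find such a decomposition with $f_j\in N_{\mathbb R}=P\Lambda_{\mathbb R}^l$. Write $1=\alpha'+\alpha''$ with $\alpha'\in I'$ and $\alpha''\in I''$.

*The part $\alpha'f$.* Regard $\Delta_{re_1},\dots,\Delta_{re_k}$ as polynomials in the variables $Y_i=X_i^r$. Their extreme coefficients are $\pm1$, so division gives
$$Y^z=\sum_ih_{z,i}\Delta_{re_i}+\rho_z .$$
Here $\rho_z$ has $Y$-exponents in $[0,d)^k$. The $Y$-radii and norms of $h_{z,i}$ and $\rho_z$ are bounded in terms of $z,d,k$. Cutting $f$, we get
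$$\alpha'f=\sum_{z,i}h_{z,i}\,(\alpha'\Delta_{re_i}f_z)+\alpha'\sum_z\rho_zf_z .$$
Each bracket lies in $N_{\mathbb R}$, because $\alpha'\Delta_{re_i}\in I\Lambda_{\mathbb R}$. Hence the last term also lies in $N_{\mathbb R}$. These vectors have radius $O(r)$, independently of $M$. Expanding the $h_{z,i}$ into monomials gives the decomposition.

*The part $\alpha''f$.* Take $\mu$ from Lemma 3.1(c), for any free direction. Then
$$\alpha''f=\alpha''(1-\mu)(1+\mu+\dots+\mu^{r-1})f+\alpha''\mu^rf .$$
The fixed element $\alpha''(1-\mu)$ lies in $I\Lambda_{\mathbb R}$, so multiplication by it is $PP'$ for a fixed matrix $P'$. The first term is therefore $Pg_1$ with $\|g_1\|=O(\|f\|)$. By Lemma 2.2, the second is $Pg_2$ with
$$\|g_2\|=O_M(r^C2^{-r}\|f\|)=O_M(\|f\|).$$
Both $g_1$ and $g_2$ have radius $O_M(r)$. Cut $g_1+g_2$ and apply $P$ to the pieces.

*Passage to $\mathbb Z$.* By Lemma 2.1, write the real summands as $X^{rz_j}Pv_j$, with $\operatorname{rad}v_j=O(r)$ independently of $M$. Lemma 2.3 gives an integral $g$ with $Pg=f$ such that $g-\sum X^{rz_j}\lfloor v_j\rfloor$ has radius $O_M(r)$ and norm $O_M(r^k)$. Cut this difference and apply $P$ to the pieces. Together with the terms $X^{rz_j}P\lfloor v_j\rfloor$, they give the required decomposition. ∎

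Put $\kappa=\max(3,\sqrt k,K)$ and
$$S(r,L)=\{\bar f\,t^q:\ \operatorname{rad}f\le\kappa r,\ \|f\|\le L,\ |q|\le\kappa r\}\subset G.$$
We use this set as an alphabet. Its elements with $q=0$ are called *blocks of mass at most $L$*. Put $\tau_i=t_i^r$, and assume from now on that $L\ge r^{k+2}$. We have the following fact.

$(*)$ *A product of at most two elements of $S(2r,L)^{\pm1}$ equals $w\,t^p$ in $G$, where $p\in\square$ and $w$ is a word of length $O(1)$ in the $\tau_i$ and in blocks at scale $r$ of mass $O(L)$.*

Indeed, by Lemma 4.4 the product equals $\bar f\,\tau^zt^p$ with $|z|=O(1)$, $\operatorname{rad}f=O(r)$ and $\|f\|=O(L+r^2)$. Cutting $f$ proves $(*)$.

**Proposition 8.3.** *There is $\ell_0$ with the following property. For every $\ell$ there is $C_\ell$, independent of $r$ and $L$, such that each null word of length at most $\ell$ over $S(r,L)$ is freely a product of at most $C_\ell$ conjugates of null words of length at most $\ell_0$ over $S(r,C_\ell L)$.*

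*Proof.* Every relator used below has length bounded independently of $\ell,r,L$. We let $\ell_0\ge3$ be a common bound, and call null words of length at most $\ell_0$ *short*.

*Step 1: reduction to the letters $\tau_i$ and blocks.* By $(*)$, for each letter $s$ and each $p\in\square$ there is a short relation $t^ps^{\pm1}=w\,t^{p'}$, in which $t^p$ and $t^{p'}$ are single letters. Apply these relations along the given word, starting with $p=0$. The last $p'$ is $0$ because the word is null. We obtain a null word of length $O_\ell(1)$ in the $\tau_i$ and blocks of mass $O(L)$.

*Step 2: commutators.* Apply Section 4 with $\{\tau_i\}$ in place of $T$, and with the set of all blocks at scale $r$ in place of $\mathcal A$. By Lemma 4.4, commutators of the $\tau_i^{\pm1}$ are blocks of mass $O(r^2)$. So the relations (R) are short.

Let $\chi$ be free. Cutting the vector $f'$ of Lemma 8.1 gives a finite set $Z_\chi\subset\{z:\chi(z)\ge1\}$, independent of $r$, such that every block $b$ of mass at most $L'\ge r^k$ satisfies
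$$b=\prod_{z\in Z_\chi}{}^zb_z$$
with blocks $b_z$ of mass $O(L')$.

By compactness, we can choose finitely many sets $Z_\chi$ such that every unit vector is greater than $1/2$, or less than $-1/2$, on one of them. These lists satisfy Proposition 4.2 for a large fixed $\varepsilon$. The resulting $\rho$ is independent of $r$. So the pushing relators and the commutators $[a,{}^zb]$ with $|z|\le\rho$ may all be taken to be short.

Now let $|z|=O_\ell(1)$ and let $a,b$ have mass $O_\ell(L)$. By Proposition 4.2 and Remark 4.3, $[a,{}^zb]$ is filled by $O_\ell(1)$ short relators involving only blocks of mass $O_\ell(L)$.

*Step 3: cancellation.* By Lemmas 4.4 and 4.1(a), convert the word into a product of $O_\ell(1)$ factors ${}^{z_j}\bar f_j$. The vector $f=\sum X^{rz_j}f_j$ lies in $N$, and it has radius $O_\ell(r)$ and norm $O_\ell(L)$.

Decompose $-f$ by Lemma 8.2 and append the corresponding conjugates of blocks. These blocks are trivial in $G$, so each costs one short relator. We may now assume that $\sum X^{rz_j}f_j=0$ in $\Lambda^m$.

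Cut each $f_j$, which takes one short relation, and straighten the conjugators by Lemma 4.1(a). Using Step 2, collect the factors that have the same conjugator. In each collection the vectors, now supported in $\square$, add up to zero. The short relations $\bar f\,\bar f'=\overline{f+f'}$ finish the reduction. ∎

**Completion of the proof of Theorem C.** Let $w$ be a null word of length $n$ over $T\cup\mathcal A$. Put
$$J=\lceil\log_2n\rceil,\qquad L_j=C^{J-j}k\,2^{J(k+2)},\qquad S_j=S(2^j,L_j)\quad(0\le j\le J),$$
with $C$ a large constant. Each $S_j$ contains $T\cup\mathcal A$.

By Lemma 4.4, each prefix of $w$ represents an element of $S_J$. So $w$ is freely a product of $n$ conjugates of null words of length $3$ over $S_J$.

For $j\ge1$, use $(*)$ to substitute for each letter of $S_j$ a word of bounded length over $S(2^{j-1},O(L_j))$ representing the same element. Leave the letters of $T\cup\mathcal A$ unchanged. This substitution is a homomorphism of free groups that fixes $w$. By Proposition 8.3, if $C$ is large, it sends every short null word over $S_j$ to a product of at most $C$ conjugates of short null words over $S_{j-1}$.

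Hence $w$ is a product of at most $nC^J$ conjugates of short null words over $S_0$. Finally, substitute for each letter of $S_0$ a word of length $O(L_0)$ over $T\cup\mathcal A$ whose prefixes have bounded $|\pi|$, again fixing $T\cup\mathcal A$. By Proposition 5.1, each short null word now has area polynomial in $L_0$. Both $C^J$ and $L_0$ are polynomial in $n$. ∎

## 9. Proof of Theorem D

We follow Baumslag's localization construction [Ba], and in addition invert two rational primes.

Let $G$ be finitely generated and metabelian, and put $H=G/G'$. By the Kaloujnine–Krasner theorem, $G$ embeds in the unrestricted wreath product of $G'$ by $H$. Its image lies in $M\rtimes H$, where $M$ is the $\mathbb ZH$-module generated by the base components of finitely many generators of $G$.

Choose $Q\cong\mathbb Z^k$ of finite index in $H$. Then $M$ is finitely generated over $\Lambda$, so its zero-divisors form a finite union of prime ideals.

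The polynomials defined by $\psi_1=1+X$ and $\psi_{j+1}=1+X\psi_1\cdots\psi_j$ are monic, have constant term $1$, and are pairwise comaximal. A prime ideal of $\Lambda$ therefore contains at most one of the $\psi_j(X_i)$ for each $i$. It also contains at most one rational prime. So we can choose $\phi_i=\psi_{j(i)}(X_i)$ for $1\le i\le k$, and distinct primes $p,p'$, all acting injectively on $M$. Put
$$A=M\bigl[(pp'\phi_1\cdots\phi_k)^{-1}\bigr],\qquad G^*=A\rtimes(H\times\mathbb Z^{k+2}),$$
where the new generators act by $\phi_1,\dots,\phi_k,p,p'$.

The group $G^*$ is metabelian and contains $G$. It has the finitely generated subgroup $A\rtimes(Q\times\mathbb Z^{k+2})$ of finite index. For this subgroup, the coordinates of a weight are
$$\log|X_i|,\qquad\log|\phi_i|,\qquad\log|p|,\qquad\log|p'| .$$

A complex point has $|p|,|p'|>1$, so it is not on the unit torus. It has no opposite point, because no absolute value is less than $1$ on two distinct primes.

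Suppose that $x,y$ are opposite ultrametric points. If $|X_i|_x>1$, then $|\phi_i|_x>1$ because $\phi_i$ is monic. Then $|X_i|_y<1$ and $|\phi_i|_y<1$, which contradicts $\phi_i(0)=1$. By symmetry, all $|X_i|\le1$ at both points. Both weights then have nonpositive coordinates, a contradiction.

By Theorems B and C, $G^*$ is finitely presented and has polynomially bounded Dehn function. ∎
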